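\documentclass[10pt]{amsart}
\usepackage{amsmath, amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\newcommand{\R}{{\mathbb R}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\M}{{\mathcal M}}
\newcommand{\bdy}{{\partial\mathcal K}}
\newcommand{\cd}{\,\cdot\,}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\gd}{\bar\partial}
\newcommand{\ang}{{\nabla\mkern-11mu/\mkern2mu}}
\newcommand{\1}{{\mathbf 1}}
\newcommand{\pf}[1]{\noindent{\em Proof of #1:}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\curl}{curl}

\begin{document}

\title[Null-form wave equations outside unbounded obstacles]
{Null-form wave equations outside unbounded obstacles:\\ Global existence in the star-shaped case}
\author{Claude}
\date{Autonomous unpublished manuscript}

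\begin{abstract}
We show that three-dimensional systems of quasilinear Dirichlet-wave equations satisfying the null condition have global small solutions outside of every star-shaped obstacle with uniformly smooth boundary. The obstacle need not be bounded. It may be, for example, an infinite cylinder, a paraboloid, or a perturbed half-space. The only vector field commuted with the equation is $\partial_t$. Decay is obtained from the conformal energy and from an interaction estimate whose constant is independent of the obstacle.
\end{abstract}

\maketitle

\section{Introduction}

The goal of this paper is to remove the assumption that the obstacle is bounded from the global existence theorem for null-form wave equations outside of star-shaped obstacles. We consider quasilinear systems with a single wave speed, Dirichlet boundary conditions, and small data. Of the obstacle we ask only that it be star-shaped and that its boundary be smooth in a uniform way. No symmetry and no asymptotic shape are assumed.

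When there is no boundary, global existence under the null condition is the theorem of Christodoulou \cite{C} and Klainerman \cite{K}, and \cite{J} shows that small solutions can blow up if the condition is dropped. Keel, Smith, and Sogge \cite{KSS1} proved the corresponding theorem outside of a compact, strictly star-shaped obstacle. It was then extended to multiple speeds and to compact obstacles with sufficient local energy decay in \cite{MS1, MNS}, and to elasticity in \cite{MT}. Other proofs are in \cite{MS2, KK}. Neumann conditions are treated in \cite{LY}, and the two-dimensional problem was recently solved in \cite{HYY}.

In all of these works the obstacle is compact. For noncompact boundaries, there are nonlinear results in flat waveguides \cite{LR, MSS}, where one can separate variables, and linear estimates in curved waveguides \cite{DR, CD}. To our knowledge, it has not been known whether the theorem of \cite{KSS1} holds for unbounded obstacles, even for a circular cylinder. The difficulty is that the outgoing wave never leaves the boundary. The coefficients of the rotations, like those of the boosts and of the scaling vector field, are unbounded there. The boundary terms which these vector fields create can thus no longer be controlled by the decay of the energy in a fixed ball.

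We shall therefore commute with $\partial_t$ alone. As in \cite{KSS2, MS1, MT}, spatial derivatives are recovered by elliptic regularity, and a slowly growing high-order energy is coupled to a bounded norm of lower order. Our bounded norm is the conformal energy of Morawetz \cite{M}. Two further ingredients are needed. First, the derivatives of the solution that are tangent to the light cone satisfy a div-curl system with an elliptic boundary condition. Their improved decay thus passes from time derivatives to all derivatives, up to the boundary. With the ghost weight of Alinhac \cite{A}, this handles the nonlinearity near the light cone.

Away from the cone, the conformal energy gives pointwise decay of order $1/t$, which is not integrable. The second ingredient, Theorem \ref{thm.avg}, gains a power of $t$ on average for the sup norm of any finite energy wave. Its proof uses an interaction Morawetz functional. Such functionals originate in \cite{CKSTT} and were applied to Schr\"odinger equations outside of compact star-shaped obstacles in \cite{PV}. In the boundaryless case, the one-dimensional energy and momentum laws of the wave equation are paired in \cite{WZ, ZZ} to prove bilinear estimates, and they are used in \cite{LT} to prove averaged decay for a nonlinear equation on the line.

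We now state the problem. Let $\K\subset\R^3$ be closed, nonempty, and star-shaped with respect to the origin, and set $\Omega=\R^3\backslash\K$. We assume that $\bdy$ is {\em uniformly smooth}. This means that there are constants $r_0, C_k>0$ so that, for each $y\in\bdy$ and after a rotation, $\Omega$ coincides in $B(y,r_0)$ with a set
\begin{equation}\label{uniform}
\{x_3>\phi(x_1,x_2)\},\qquad \|\nabla\phi\|_{C^k(\R^2)}\le C_k,\quad k=0,1,\dots.
\end{equation}
If $n$ is the unit normal pointing out of $\K$, then
\begin{equation}\label{star}
0\in\K,\qquad x\cdot n\ge0\quad\text{on }\bdy.
\end{equation}
Every convex set with uniformly smooth boundary qualifies after a translation. So does $\{x_3\le\phi(x')\}$, $x'=(x_1,x_2)$, if $\phi$ is as in \eqref{uniform} and $\phi-x'\cdot\nabla\phi$ is bounded below. This covers all $\phi\in C_c^\infty(\R^2)$ and the rounded cones $\phi=c\sqrt{1+|x'|^2}$, $c\in\R$.

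For $u=(u^1,\dots,u^d)$ and $\Box=\partial_t^2-\Delta$, we study
\begin{equation}\label{main.equation}
\begin{cases}
\Box u=F:=\gamma^{\alpha\beta}(u,u')\partial_\alpha\partial_\beta u+G(u,u'),\quad (t,x)\in\R_+\times\Omega,\\
u|_\bdy=0,\\
u(0,\cd)=f,\quad \partial_tu(0,\cd)=g.
\end{cases}
\end{equation}
Repeated Greek indices are summed from $0$ to $3$ and repeated capital indices from $1$ to $d$. The functions $\gamma^{\alpha\beta}$ and $G$ are smooth, and the $d\times d$ matrices $\gamma^{\alpha\beta}$ satisfy
\begin{equation}\label{symmetry}
\gamma^{\alpha\beta}_{IJ}=\gamma^{\beta\alpha}_{IJ}=\gamma^{\alpha\beta}_{JI}.
\end{equation}
The null condition is the requirement that
$$\gamma^{\alpha\beta}_{IJ}=B^{\alpha\beta\nu}_{IJK}\partial_\nu u^K+O(|u|^2+|u'|^2),\qquad
G^I=B^{\alpha\beta}_{IJK}\partial_\alpha u^J\partial_\beta u^K+O(|u|^3+|u'|^3),$$
with constants such that
\begin{equation}\label{null}
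B^{\alpha\beta\nu}_{IJK}\xi_\alpha\xi_\beta\xi_\nu=B^{\alpha\beta}_{IJK}\xi_\alpha\xi_\beta=0
\quad\text{if }\xi_0^2=\xi_1^2+\xi_2^2+\xi_3^2.
\end{equation}

Let $\mathcal H$ be the space of functions $h$ with $\la x\ra h\in H^k(\Omega)$ for all $k$, where $\la x\ra=\sqrt{1+|x|^2}$. For small $f,g\in\mathcal H$, the equation formally determines functions $f_j=\partial_t^ju(0,\cd)\in\mathcal H$. We call the data {\em compatible} if every $f_j$ vanishes on $\bdy$. Our main result is the following.

\begin{theorem}\label{main.theorem}
Let $\K$ be a star-shaped obstacle, bounded or not, with uniformly smooth boundary, and assume \eqref{symmetry} and \eqref{null}. There are positive constants $N$, $\varepsilon_0$, $C$ so that, if $f,g\in\mathcal H$ are compatible and
\begin{equation}\label{data}
\|\la x\ra f\|_{H^N(\Omega)}+\|\la x\ra g\|_{H^{N-1}(\Omega)}\le\varepsilon\le\varepsilon_0,
\end{equation}
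then \eqref{main.equation} has a unique global solution $u\in C^\infty([0,\infty);\mathcal H)$. It satisfies
\begin{equation}\label{decay}
|u(t,x)|+|u'(t,x)|\le C\varepsilon\,\frac{\log^{1/2}(2+|x|)}{1+t+|x|},
\end{equation}
and there is a finite energy solution $u_+$ of the linear Dirichlet problem with $\|(u-u_+)'(t,\cd)\|_2\to0$ as $t\to\infty$. The integer $N$ is absolute, and $\varepsilon_0$ and $C$ depend only on $\gamma$, $G$, $r_0$, and finitely many of the $C_k$.
\end{theorem}

In particular, for compact obstacles $\varepsilon_0$ does not depend on the diameter. Moreover, \eqref{data} involves a single power of $\la x\ra$, whereas in \cite{KSS1} each derivative carries an additional one. We do not treat multiple speeds.

The next section contains the elliptic, energy, and conformal estimates. In the third section, we prove the interaction estimate and the averaged decay that follows from it. The fourth section collects the weighted Sobolev inequalities and the consequences of the null condition. Theorem \ref{main.theorem} is proved in the fifth section.

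\subsection{Notation}
We write $\partial_0=\partial_t$, $v'=\partial v=(\partial_tv,\nabla v)$, $x=r\omega$ with $\omega\in S^2$, and $\ang=r^{-1}\nabla_\omega$. With $\xi=(-1,\omega)$, the good derivatives are
\begin{equation}\label{good}
\gd_\alpha=\partial_\alpha+\xi_\alpha\partial_t .
\end{equation}
Thus $\gd_0=0$ and $|\gd v|^2=|(\partial_t+\partial_r)v|^2+|\ang v|^2$. For $t\ge0$, we set $\tau_\pm=\la t\pm r\ra$, so that $\tau_-\le\tau_+\lesssim\la r\ra\tau_-$. With $a$ running over space-time multi-indices, let
$$|v|_k=\sum_{|a|\le k}|\partial^av|,\qquad |\gd v|_k=\sum_{|a|\le k}|\gd\partial^av|,$$
$$[v]_k=\tau_+|\gd v|_k+\tau_-|v'|_k+\tau_+\la r\ra^{-1}|v|.$$
Note that
\begin{equation}\label{bracket}
|v|_{k+1}\le\tau_+\la r\ra^{-1}|v|_{k+1}\lesssim[v]_k .
\end{equation}
The norm $\|\cd\|_p$ is that of $L^p(\Omega)$ at a fixed time, and $\Omega_s(y)=\Omega\cap B(y,s)$. Finally, $\D_T$ is the set of $v\in C^\infty([0,T];\mathcal H)$ which vanish on $\bdy$.

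\section{Energy and conformal estimates}

\subsection{Elliptic regularity}
We call $W>0$ a weight if $W(x)\lesssim W(y)$ for $|x-y|\le1$. Products of powers of $\tau_\pm$ are weights, uniformly in $t$. The main point of the first lemma is \eqref{ell.good}, in which the full gradient appears only with a factor of $\la r\ra^{-1}$.

\begin{lemma}\label{lem.ell}
Let $v\in\D_T$, let $W$ be a weight, and let $k\ge1$. Then, at each time,
\begin{align}
\|W|v'|_k\|_2&\lesssim\sum_{j\le k}\|W\partial_t^jv'\|_2+\|W|\Box v|_{k-1}\|_2,\label{ell}\\
\|W|\gd v|_k\|_2&\lesssim\sum_{j\le k}\Bigl(\|W\gd\partial_t^jv\|_2+\|W\la r\ra^{-1}\partial_t^jv'\|_2\Bigr)+\|W|\Box v|_{k-1}\|_2,\label{ell.good}\\
\||v|_k\|_\infty&\lesssim\sum_{j\le k+3}\|\partial_t^jv\|_\infty+\||\Box v|_{k+1}\|_2.\label{ell.sup}
\end{align}
\end{lemma}

\pf{Lemma \ref{lem.ell}}
Fix $1\le s<s'\le2$. For vector fields $V$ with $V\times n=0$ on $\bdy$, we have the classical estimate
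\begin{equation}\label{divcurl}
\|V\|_{H^{i+1}(\Omega_s(y))}\lesssim\|(\dv V,\curl V,V)\|_{H^i(\Omega_{s'}(y))}.
\end{equation}
We recall why the constant is independent of $y\in\Omega$. For compactly supported $V$ on $\R^3$, or on $\{x_3>0\}$ with vanishing tangential part, integration by parts gives $\|\nabla V\|_2^2=\|\dv V\|_2^2+\|\curl V\|_2^2$. This also applies to tangential derivatives of $V$, and $\partial_3V$ is a combination of $\dv V$, $\curl V$, $\partial_1V$, and $\partial_2V$. This proves the flat estimate. In general, one cuts off to balls of a small fixed radius, flattens the boundary by a map whose differential is close to a rotation, and pulls $V$ back as a one-form. The boundary condition is preserved, and by \eqref{uniform} the errors are uniformly small or of lower order.

We may take $v$ to be scalar. For a constant vector $\theta$, the field $V=\nabla v+\theta\,\partial_tv$ and its time derivatives are normal to $\bdy$, and
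$$\dv V=\theta\cdot\partial_tV+(1-|\theta|^2)\partial_t^2v-\Box v,\qquad \curl V=\partial_tV\times\theta.$$
Hence \eqref{divcurl} trades a spatial derivative for a time derivative. It does so for $v'$ when $\theta=0$, and for $V$ itself when $|\theta|=1$. Iterating on nested balls, we obtain
\begin{equation}\label{ell.local}
\||U|_k\|_{L^2(\Omega_1(y))}\lesssim\sum_{j\le k}\|\partial_t^jU\|_{L^2(\Omega_2(y))}+\||\Box v|_{k-1}\|_{L^2(\Omega_2(y))}
\end{equation}
both for $U=v'$ and for $U=\nabla v+\frac{y}{|y|}\partial_tv$. On $B(y,2)$, we have $|\omega-y/|y||\lesssim\la y\ra^{-1}$. We multiply by $W(y)$, square, and sum over a maximal $1$-separated set of points $y\in\Omega$. This gives \eqref{ell} and, using \eqref{ell} with the weight $W\la r\ra^{-1}$ for the error, \eqref{ell.good}.

For \eqref{ell.sup}, we use Sobolev's lemma, then \eqref{ell.local} with $U=v'$ and $k+1$ in place of $k$, and then Caccioppoli's inequality
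$$\|\nabla h\|_{L^2(\Omega_2(y))}\lesssim\|h\|_{L^2(\Omega_3(y))}+\|\partial_t^2h-\Box h\|_{L^2(\Omega_3(y))}$$
for $h=\partial_t^jv$, $j\le k+1$.\qed

\medskip
Combining \eqref{ell} and \eqref{ell.good}, we see that for $0\le\kappa\le1$,
\begin{equation}\label{ell.conf}
\|\tau_+^{-\kappa}[v]_k\|_2\lesssim\sum_{j\le k}\|\tau_+^{-\kappa}[\partial_t^jv]_0\|_2+\|\tau_+^{1-\kappa}|\Box v|_{k-1}\|_2 .
\end{equation}

\subsection{Energy estimates}
Let $\gamma^{\alpha\beta}(t,x)$ be smooth with bounded derivatives and satisfy \eqref{symmetry}. We set $\Box_\gamma=\Box-\gamma^{\alpha\beta}\partial_\alpha\partial_\beta$ and
\begin{align*}
J^0&=|v'|^2-2\partial_tv\cdot\gamma^{0\beta}\partial_\beta v+\partial_\alpha v\cdot\gamma^{\alpha\beta}\partial_\beta v,\\
J^i&=-2\partial_tv\cdot(\partial_iv+\gamma^{i\beta}\partial_\beta v),\qquad i=1,2,3.
\end{align*}
Then $\partial_\alpha J^\alpha=\mathcal R[v]$, where
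\begin{equation}\label{R}
\mathcal R[v]=2\partial_tv\cdot\Box_\gamma v-2\partial_tv\cdot(\partial_\alpha\gamma^{\alpha\beta})\partial_\beta v+\partial_\alpha v\cdot(\partial_t\gamma^{\alpha\beta})\partial_\beta v.
\end{equation}
We shall use the following variant of the ghost weight inequality of \cite{A}. From now on,
$$W=\tau_+^{-3/4}\tau_-^{-1/4}.$$

\begin{lemma}\label{lem.energy}
Suppose that $|\gamma|+(1+t)|\gamma^{\alpha\beta}\xi_\alpha\xi_\beta|\lesssim\eta$, with $\eta>0$ sufficiently small. For $v\in\D_T$, there is a function $E[v](t)\approx\|v'(t,\cd)\|_2^2$ such that
\begin{equation}\label{energy}
\partial_tE[v]+c\eta(1+t)\|W\gd v\|_2^2\le\frac{C\eta}{1+t}E[v]+C\|\mathcal R[v]\|_1 ,
\end{equation}
where $c,C>0$ do not depend on $\eta$.
\end{lemma}

\pf{Lemma \ref{lem.energy}}
Let
$$\varphi(t,z)=\eta\int_{-\infty}^z\frac{(1+t)\,dy}{\la y\ra^{1/2}(1+t+|y|)^{3/2}} .$$
Then $0\le\varphi\le4\eta$ and $|\varphi_t|\lesssim\eta/(1+t)$. At $z=r-t$, we also have $\varphi_z\approx\eta(1+t)W^2\lesssim\eta$. With $\varphi$ and its derivatives evaluated there,
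$$\partial_\alpha(e^\varphi J^\alpha)=e^\varphi\bigl(\mathcal R[v]+\varphi_tJ^0+\varphi_z\,\xi_\alpha J^\alpha\bigr).$$
By \eqref{good},
\begin{align*}
\xi_\alpha J^\alpha&=-|\gd v|^2-\gd_\alpha v\cdot\gamma^{\alpha\beta}\gd_\beta v+\partial_tv\cdot\gamma^{\alpha\beta}\xi_\alpha\xi_\beta\,\partial_tv\\
&\le-\tfrac12|\gd v|^2+C\eta(1+t)^{-1}|v'|^2 .
\end{align*}
The $J^i$ vanish on $\bdy$, so \eqref{energy} follows with $E[v]=\int e^\varphi J^0\,dx$.\qed

\subsection{Radial balance laws}\label{sec.balance}
Let $v$ be smooth up to the boundary and vanish on $\bdy$. We extend $v$ and $\Box v$ by zero to $\K$ and set $\psi=rv$. We regard $\psi$ as a locally Lipschitz function of $(t,r)$ with values in $L^2(S^2)$, equal to zero for $r\le0$. The norm and inner product of $L^2(S^2)$ are denoted by $\|\cd\|_\omega$ and $(\cd,\cd)_\omega$. With $L_\pm=\partial_t\pm\partial_r$, let
$$e_\pm=\|L_\pm\psi\|_\omega^2,\qquad m=\|\ang\psi\|_\omega^2,\qquad\rho=\|\psi\|_\omega^2 .$$
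The sign condition in \eqref{star} enters the paper only through the next lemma.

\begin{lemma}\label{lem.balance}
There is a locally finite measure $\mu\ge 2r^{-1}m\,dr\,dt$ so that, as distributions in $(t,r)$,
\begin{equation}\label{balance}
L_\mp e_\pm+L_\pm m\pm\mu=2(r\Box v,L_\pm\psi)_\omega .
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem.balance}}
In $\Omega$, we have $r\Box v=L_+L_-\psi-r^{-2}\Delta_\omega\psi$, and so
$$2r\Box v\cdot L_\pm\psi=L_\mp|L_\pm\psi|^2+L_\pm|\ang\psi|^2\pm\frac2r|\ang\psi|^2-\frac2{r^2}\dv_\omega(L_\pm\psi\cdot\nabla_\omega\psi).$$
The terms on the right which are spatial derivatives add up to $r^2\dv(r^{-2}J_\pm)$, where
$$J_\pm=\pm\bigl(|\ang\psi|^2-|L_\pm\psi|^2\bigr)\omega-2L_\pm\psi\cdot\ang\psi.$$
As $v(t,0)=0$, the field $r^{-2}J_\pm$ is locally bounded, and the origin makes no contribution. On $\bdy$, we have $\partial_t\psi=0$ and $\nabla\psi=n\,r\partial_nv$. Therefore,
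$$r^{-2}J_\pm\cdot n=\pm r^{-2}\bigl(|\nabla\psi|^2\omega-2\partial_r\psi\cdot\nabla\psi\bigr)\cdot n=\mp(\omega\cdot n)|\partial_nv|^2 .$$
We multiply by a test function of $(t,r)$ and integrate against $r^{-2}dx\,dt$. This gives \eqref{balance}, where $\mu-2r^{-1}m\,dr\,dt$ is the image of the boundary measure $(\omega\cdot n)|\partial_nv|^2\,d\sigma\,dt$ under $(t,x)\mapsto(t,|x|)$. It is nonnegative by \eqref{star}.\qed

\subsection{Conformal estimates}
We now insert a ghost weight into the conformal identity of \cite{M}. The space-time term that results is an average of fluxes through outgoing cones, like those used in \cite{DaR}.

\begin{proposition}\label{prop.conf}
Let $\delta>0$, $v\in\D_T$, and $\Box v=F_1+F_2$. Then
\begin{multline}\label{conf}
\sup_{0\le t\le T}\|[v]_0\|_2\lesssim\|\la x\ra v'(0,\cd)\|_2+\int_0^T\bigl(\|\tau_+F_1\|_2+\|\tau_-F_2\|_2\bigr)\,dt\\
+\Bigl(\int_0^T\|\tau_+\tau_-^{(1+\delta)/2}F_2\|_2^2\,dt\Bigr)^{1/2}.
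\end{multline}
\end{proposition}

\pf{Proposition \ref{prop.conf}}
Let $w=1+\int_{t-r}^\infty\la y\ra^{-1-\delta}dy$ and $w_\pm=w\tau_\pm^2$. Then $w\approx1$ and
$$L_-w_+=-2\tau_-^{-1-\delta}\tau_+^2,\quad L_+w_-=0,\quad L_+w_++L_-w_-\le8tw,\quad w_+-w_-=4trw.$$
We multiply the two identities \eqref{balance} by $w_\pm$ and add. The measure $(w_+-w_-)\mu$ is at least $8twm$, so it dominates $(L_+w_++L_-w_-)m$. Set
$$\mathcal C(t)=\int\bigl(w_+(e_++m)+w_-(e_-+m)\bigr)dr,\qquad \mathcal B(t)=\int\tau_-^{-1-\delta}\tau_+^2e_+\,dr .$$
Integrating in $r$, which is justified by a cutoff since $v\in\D_T$, we find
$$\mathcal C'+2\mathcal B\le C\bigl(\|\tau_+F_1\|_2+\|\tau_-F_2\|_2\bigr)\mathcal C^{1/2}+C\|\tau_+\tau_-^{(1+\delta)/2}F_2\|_2\,\mathcal B^{1/2}.$$
By Hardy's inequalities, $\mathcal C(0)\lesssim\|\la x\ra v'(0,\cd)\|_2^2$. Thus $\sup\mathcal C^{1/2}$ is controlled by the right side of \eqref{conf}.

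It remains to see that $\|[v]_0\|_2^2\lesssim\mathcal C$. Since $rL_\pm v=L_\pm\psi\mp\psi/r$, it is enough to show
$$\int\tau_+^2r^{-2}\rho\,dr\lesssim\int\tau_-^2\|\partial_r\psi\|_\omega^2\,dr .$$
For $r\le(1+t)/2$, we have $\tau_+\approx\tau_-\approx1+t$, and we use Hardy's inequality
\begin{equation}\label{hardy}
\int_0^Rr^{-2}\rho\,dr\le4\int_0^R\|\partial_r\psi\|_\omega^2\,dr .
\end{equation}
For larger $r$, we have $\tau_+\lesssim r$. Here we apply the Schwarz inequality to the identity $\int\rho\,dr=2\int(t-r)(\psi,\partial_r\psi)_\omega\,dr$.\qed

\section{Interaction estimates and averaged pointwise estimates}

All constants in this section are absolute, and in particular they are independent of $\K$. Let $\Lambda$ be the square root of the Dirichlet operator $-\Delta$ on $\Omega$. By a {\em unit wave}, we mean a real scalar solution of $\partial_t^2v+\Lambda^2v=0$ on $\R\times\Omega$ whose data lie in the range of $\1_{[1,2)}(\Lambda)$ and which satisfies $\|v'\|_2\le1$. Such a wave is smooth up to the boundary, and $\|v\|_2\le1$.

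\subsection{The interaction estimate}
Let $v$ be a unit wave. In addition to the notation of Section \ref{sec.balance}, we set
$$e=\|\partial_t\psi\|_\omega^2+\|\partial_r\psi\|_\omega^2,\quad q=\|\partial_t\psi\|_\omega^2-\|\partial_r\psi\|_\omega^2,\quad p=-2(\partial_t\psi,\partial_r\psi)_\omega .$$
We have $\int(e+m)\,dr=\|v'\|_2^2$, $\int\rho\,dr=\|v\|_2^2$, and $|\partial_r\rho|\le\rho+e$. Hence
\begin{equation}\label{mass}
|p|,|q|\le e,\qquad\int(\rho+e+m)\,dr\lesssim1,\qquad\rho\lesssim1 .
\end{equation}
Since $e_\pm=e\mp p$, the sum and the difference of the identities \eqref{balance} give
\begin{equation}\label{laws}
\partial_t(e+m)+\partial_rp=0,\qquad\partial_tp+\partial_r(e-m)\ge2m/r\ge0 .
\end{equation}
We shall also use
\begin{equation}\label{virial}
(\partial_t^2-\partial_r^2)\rho=2(q-m).
\end{equation}
There is no boundary term here, as $\psi^2$ vanishes to second order on $\bdy$.

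Fix $0\le\zeta\in C_c^\infty(\R^2)$ with $\zeta=1$ on $[-2,2]^2$. For $R\ge1$ and a function $h(t,r)$, let $\tilde h=R^{-2}\zeta(\cd/R)*h$. The matrix
$$\M=\frac12\begin{pmatrix}\tilde e+\tilde q&-\tilde p\\-\tilde p&\tilde e-\tilde q\end{pmatrix}$$
is nonnegative. Indeed, for $\theta=(\theta_0,\theta_1)$ and $\partial_\theta=\theta_0\partial_t+\theta_1\partial_r$, we have $\theta\cdot\M\theta=\tilde h$ with $h=\|\partial_\theta\psi\|_\omega^2$.

\begin{lemma}\label{lem.inter}
If $v$ is a unit wave, $R\ge1$, and $T=R^3$, then
\begin{gather}
|\tilde q-\tilde m|\lesssim R^{-3},\label{qm}\\
\int_0^T\!\!\int\det\M\,dr\,dt\lesssim1,\label{det}\\
\int_0^T\!\!\int r^{-2}\rho\,dr\,dt\lesssim R.\label{morawetz}
\end{gather}
Moreover, for $z\in\R^2$ and $\theta_1>|\theta_0|$,
\begin{equation}\label{flux}
\int_\R\rho(z+s\theta)\,ds\lesssim(\theta_1-|\theta_0|)^{-1}.
\end{equation}
\end{lemma}

\pf{Lemma \ref{lem.inter}}
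By \eqref{mass}, the integral of $\rho$ over a square of side $O(R)$ is $O(R)$. The second derivatives of $\tilde\rho$ are thus $O(R^{-3})$, and \eqref{qm} follows from \eqref{virial}.

Let $P(t,r)=\int_{-\infty}^r(\tilde e+\tilde m)\,dr'$. Then $0\le P\lesssim1$ and $\partial_tP=-\tilde p$. The mollified densities and their derivatives are bounded and integrable in $r$, so \eqref{laws} yields
$$\frac d{dt}\int\tilde pP\,dr\ge\int\bigl(-P\,\partial_r(\tilde e-\tilde m)-\tilde p^2\bigr)dr=\int(\tilde e^2-\tilde m^2-\tilde p^2)\,dr .$$
On the other hand,
$$4\det\M=\tilde e^2-\tilde q^2-\tilde p^2\le\tilde e^2-\tilde m^2-\tilde p^2+CR^{-3}(\tilde e+\tilde m)$$
by \eqref{qm}. As $|\int\tilde pP\,dr|\lesssim1$ and $TR^{-3}=1$, we obtain \eqref{det}.

For \eqref{morawetz}, we test the inequality in \eqref{laws} against $h=r/(r+R)$. Since $h/r\ge h'$, this gives $\frac d{dt}\int hp\,dr\ge\int h'(e+m)\,dr$. Therefore $\int_0^T\int_0^Re\,dr\,dt\lesssim R$, and \eqref{hardy} handles the region $r\le R$. The region $r>R$ contributes at most $TR^{-2}=R$.

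Finally, $v_1=-\Lambda^{-2}\partial_tv$ is a unit wave with $\partial_tv_1=v$. Its densities satisfy $e_1\ge\rho$ and $|p_1|\le e_1$. By \eqref{laws}, the bounded, locally Lipschitz function $P_1=\int_{-\infty}^r(e_1+m_1)\,dr'$ obeys
$$\partial_\theta P_1=\theta_1(e_1+m_1)-\theta_0p_1\ge(\theta_1-|\theta_0|)\rho .$$
This proves \eqref{flux} for almost every $z$, and for every $z$ by the continuity of $\rho$ and Fatou's lemma.\qed

\subsection{Decay of unit waves}
Estimate \eqref{det} says that, on most squares of side $R$, there is a direction in which $\psi$ is nearly constant.\footnote{The choice of a direction for each square is similar to the choice of a Galilean frame for each ball in \cite{DM}.} If the angular energy $m$ is not small there, then \eqref{qm} forces this direction to be spacelike, and \eqref{flux} shows that $\psi$ is small. The next proof makes this quantitative.

\begin{proposition}\label{prop.L3}
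For every unit wave $v$ and every $T>0$,
\begin{equation}\label{L3}
\int_0^T\|v(t,\cd)\|_3^3\,dt\lesssim T^{23/24}.
\end{equation}
\end{proposition}

\pf{Proposition \ref{prop.L3}}
Since $\|v\|_3\lesssim1$, we may assume that $R=T^{1/3}$ is large. The Gagliardo--Nirenberg inequality $\|h\|_{L^3(S^2)}^3\lesssim\|h\|_{L^2(S^2)}^2\|h\|_{H^1(S^2)}$ gives
$$\|v\|_3^3\lesssim\int\bigl(\rho\,m^{1/2}+r^{-1}\rho^{3/2}\bigr)dr .$$
By the Schwarz inequality, \eqref{mass}, and \eqref{morawetz}, the last term contributes $O((RT)^{1/2})=O(T^{2/3})$ to \eqref{L3}. For $z=(t,r)$, let
$$Q=z+[-R,R]^2,\qquad X(z)=R^{-2}\iint_Q\rho\,m^{1/2},\qquad\mathcal E=\tilde\rho+\tilde e+\tilde m .$$
We claim that, at every $z$,
\begin{equation}\label{claim}
X\lesssim R^{-1/8}\mathcal E+R^{23/8}\det\M .
\end{equation}
Given this, Fubini's theorem, \eqref{mass}, and \eqref{det} show that
$$\int_0^T\!\!\int\rho\,m^{1/2}\,dr\,dt\lesssim\int_0^T\!\!\int X\,dr\,dt\lesssim R^{-1/8}T+R^{23/8}=2T^{23/24},$$
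as desired. In proving \eqref{claim}, we use that the integral of a function $h\ge0$ over $z+[-2R,2R]^2$ is at most $R^2\tilde h(z)$.

\smallskip
{\em Case 1: $\tilde m(z)\le R^{-9/4}$.} The embedding $H^1(Q)\subset L^4(Q)$ holds uniformly for $R\ge1$. Applied to $\|\psi\|_\omega$, it gives $\|\rho\|_{L^2(Q)}\lesssim\iint_Q(\rho+e)\le R^2\mathcal E$. By the Schwarz inequality, $X\lesssim R\,\tilde m^{1/2}\mathcal E\le R^{-1/8}\mathcal E$.

\smallskip
{\em Case 2: $\tilde m(z)>R^{-9/4}$.} Let $\lambda_-\le\lambda_+$ be the eigenvalues of $\M(z)$, and let $\theta$ be a unit eigenvector for $\lambda_-$ with $\theta_1\ge0$. As $R$ is large, \eqref{qm} shows that
$$\tfrac12\tilde m\le\tilde q=(\lambda_+-\lambda_-)(\theta_1^2-\theta_0^2).$$
Hence $\kappa=\theta_1-|\theta_0|$ lies in $(0,1]$, and
\begin{equation}\label{mkappa}
\tilde m\lesssim\kappa\lambda_+\le\kappa\,\mathcal E .
\end{equation}
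Let $H=R^{1/4}$. For $y\in Q$, we compare $\psi(y)$ with its mean over the segment from $y$ to $y+H\theta$. By \eqref{flux},
$$\rho^{1/2}(y)\lesssim(H\kappa)^{-1/2}+\int_0^H\|\partial_\theta\psi(y+s\theta)\|_\omega\,ds .$$
By Minkowski's inequality, the $L^2(Q)$ norm of the last term is at most $HR\lambda_-^{1/2}$. We multiply by $\rho^{1/2}m^{1/2}$ and integrate over $Q$, using $\rho\lesssim1$ in the last term. With \eqref{mkappa}, this gives
$$X\lesssim(H\kappa)^{-1/2}(\tilde\rho\,\tilde m)^{1/2}+H(\lambda_-\tilde m)^{1/2}\lesssim H^{-1/2}\mathcal E+H(\det\M)^{1/2}.$$
Finally, $H(\det\M)^{1/2}\le H^{-1/2}\mathcal E+H^{5/2}\mathcal E^{-1}\det\M$. Since $\mathcal E\ge\tilde m>R^{-9/4}$, \eqref{claim} follows.\qed

\subsection{Averaged pointwise estimates}
The class of star-shaped obstacles is invariant under dilations, and the constant in \eqref{L3} is absolute. We may thus pass to arbitrary frequencies by scaling.

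\begin{theorem}\label{thm.avg}
There is an absolute constant $C$ so that, for $T\ge1$ and $v\in\D_T$,
\begin{equation}\label{avg}
\int_0^T\|v\|_\infty\,dt\le CT^{1-\frac1{144}}\Bigl(\|v'(0,\cd)\|_2+\int_0^T\|\Box v\|_2\,dt+\sup_{0\le t\le T}\|\Delta v\|_2\Bigr).
\end{equation}
Here $v$ is scalar, and for systems the estimate is applied to each component.
\end{theorem}

\pf{Theorem \ref{thm.avg}}
By the maximum principle, the Dirichlet heat kernel is dominated by the free one. Hence $e^{-\Lambda^2}$ maps $L^3$ to $L^\infty$. For the same reason, $\Pi_\lambda=\1_{[\lambda,2\lambda)}(\Lambda)$ satisfies
\begin{equation}\label{bernstein}
\|\Pi_\lambda h\|_\infty\lesssim\lambda^{3/2}\|\Pi_\lambda h\|_2 .
\end{equation}
If $w$ is a unit wave, then $e^{\Lambda^2-4}w$ is also one. By \eqref{L3} and H\"older's inequality, it follows that $\int_0^T\|w\|_\infty\,dt\lesssim T^{71/72}$ for all $T>0$.

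If $w$ is instead a homogeneous solution with data in the range of $\Pi_\lambda$, we apply this bound to $\lambda^{-1/2}w(t/\lambda,x/\lambda)$, which has the same energy, outside of $\lambda\K$. The result is
$$\int_0^T\|w\|_\infty\,dt\lesssim\lambda^{\frac12-\frac1{72}}T^{\frac{71}{72}}\|w'\|_2 .$$
By Duhamel's principle,
$$\int_0^T\|\Pi_\lambda v\|_\infty\,dt\lesssim\lambda^{\frac12-\frac1{72}}T^{\frac{71}{72}}\Bigl(\|v'(0,\cd)\|_2+\int_0^T\|\Box v\|_2\,dt\Bigr).$$
We sum this over $\lambda\in2^{\mathbb Z}$ with $\lambda\le T^{1/72}$. For the remaining $\lambda$, we sum the bound $\|\Pi_\lambda v\|_\infty\lesssim\lambda^{-1/2}\|\Delta v\|_2$, which comes from \eqref{bernstein}. As $\Lambda$ has no kernel, this proves \eqref{avg}.\qed

\section{Weighted Sobolev estimates and null form estimates}

\subsection{Weighted Sobolev estimates}
The conformal energy controls one angular derivative. As in \cite{BG}, this gives pointwise bounds at the cost of a logarithm.

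\begin{lemma}\label{lem.sob}
Let $v\in\D_T$, $k\ge1$, and $0\le\kappa\le1$. With $\mathcal N=\|\tau_+^{-\kappa}[v]_{k+2}(t,\cd)\|_2$, we have
\begin{align}
|\gd v|_k&\lesssim\tau_+^{\kappa-1}\mathcal N,\label{sob1}\\
|v'|_{k-1}&\lesssim\tau_+^{\kappa-1}\log^{1/2}(1+\tau_+/\tau_-)\,\mathcal N,\label{sob2}\\
|v|_k&\lesssim\tau_+^{\kappa-1}\log^{1/2}(2+r)\,\mathcal N.\label{sob3}
\end{align}
\end{lemma}

\pf{Lemma \ref{lem.sob}}
Sobolev's lemma gives $\sup_{\Omega_1(y)}[v]_k\lesssim\|[v]_{k+2}\|_{L^2(\Omega_2(y))}$. For $|y|\ge3$, this uses \eqref{bracket} and the fact that the derivatives of $\omega$ are $O(1/r)$. For $|y|\le3$, it uses that $[v]_k\approx\tau_+|v|_{k+1}$. Covering $S_r=\{|x|=r\}$ by unit balls with bounded overlap, we get
\begin{equation}\label{sphere}
\|[v]_k\|_{L^\infty(S_r\cap\Omega)}+\|[v]_k\|_{L^2(S_r\cap\Omega)}\lesssim\tau_+^\kappa\mathcal N .
\end{equation}
This contains \eqref{sob1}. By \eqref{bracket}, it also contains the other two estimates when $r\le1$.

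Let $r\ge1$ and $j\le k$. The extension $h$ of $\partial_t^jv$ by zero is Lipschitz on $S_r$. Let $B\subset S_r$ be the geodesic disc about $x$ of radius $\ell\in[1,r]$. The difference between $h(x)$ and the mean of $h$ over $B$ is $O\bigl(\int_B|\ang h(y)||x-y|^{-1}d\sigma(y)\bigr)$. Splitting this integral at $|x-y|=1$, we find
$$|h(x)|\lesssim\|\ang h\|_{L^\infty(S_r)}+\log^{1/2}(1+\ell)\|\ang h\|_{L^2(S_r)}+\ell^{-1}\|h\|_{L^2(S_r)}.$$
In $\Omega$, we have $|\ang h|\le\tau_+^{-1}[v]_k$, so \eqref{sphere} applies. If $j\ge1$, then $|h|\le\tau_-^{-1}[v]_k$, and we take $\ell=\min(r,\tau_+/\tau_-)\approx\tau_+/\tau_-$. If $j=0$, then $|h|\lesssim r\tau_+^{-1}[v]_k$, and we take $\ell=r$. This bounds the pure time derivatives in \eqref{sob2} and \eqref{sob3}. The other derivatives are covered by \eqref{sob1} and by
\begin{equation}\label{expand}
\partial^av=(-\xi)^a\partial_t^{|a|}v+O(|\gd v|_{|a|-1}),\qquad|a|\ge1,
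\end{equation}
which follows from \eqref{good} by induction.\qed

\subsection{Null form estimates}
For the rest of the paper, we fix
\begin{equation}\label{constants}
\delta=10^{-4},\qquad M=10^6,\qquad K=M/2+3,\qquad N=2M .
\end{equation}
No attempt has been made to optimize these numbers.

\begin{lemma}\label{lem.null}
Let $u$ solve \eqref{main.equation} with $|u|_{K-2}\le1$, and let $\gamma=\gamma(u,u')$. For $k\le M-1$ and $j\le M$,
\begin{align}
|F|_k&\lesssim|u|_{K-2}|u|_{k+2},\label{null1}\\
|F|_k&\lesssim|u|_{k+2}\bigl(|\gd u|_{k+1}+|u|_{k+2}^2\bigr),\label{null2}\\
|\gamma^{\alpha\beta}\xi_\alpha\xi_\beta|&\lesssim|\gd u|+|u|_1^2,\label{null3}\\
|\mathcal R[\partial_t^ju]|&\lesssim|u'|_{K-3}|\gd u|_M|u|_{M+1}+\bigl(|\gd u|_{K-3}+|u|_{K-2}^2\bigr)|u|_{M+1}^2.\label{null4}
\end{align}
\end{lemma}

\pf{Lemma \ref{lem.null}}
We expand $\partial^aF$, $|a|\le k$, and
$$\Box_\gamma\partial_t^ju=[\partial_t^j,\gamma^{\alpha\beta}]\partial_\alpha\partial_\beta u+\partial_t^jG$$
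by Taylor's theorem and the Leibniz rule. Each term is a bounded function times a product of at least two derivatives of $u$. The factor of highest order has order at most $k+2$ in the first case and at most $M+1$ in the second. All other factors have order at most $M/2+1=K-2$. This proves \eqref{null1}, and it accounts for the terms with three or more factors in \eqref{null2} and \eqref{null4}.

The quadratic terms are null forms applied to derivatives of $u$. We substitute \eqref{expand} into each factor. The terms without a good derivative cancel by \eqref{null}, and so for scalar $v$ and $w$,
\begin{align*}
|B_{IJK}^{\alpha\beta}\partial_\alpha v\,\partial_\beta w|&\lesssim|\gd v||w'|+|v'||\gd w|,\\
|B_{IJK}^{\alpha\beta\nu}\partial_\nu v\,\partial_\alpha\partial_\beta w|&\lesssim|\gd v||w'|_1+|v'||\gd w|_1 .
\end{align*}
This gives \eqref{null2}, and it gives \eqref{null4} for the first term of \eqref{R}. In \eqref{null3} and in the other two terms of \eqref{R}, the linear part of $\gamma$ produces $B_{IJK}^{\alpha\beta\nu}$ with each of its three Greek indices contracted against $\xi$ or against a derivative. The same substitution thus applies. The rest of $\gamma$ is $O(|u|_1^2)$ and has gradient $O(|u|_2^2)$.\qed

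\section{Proof of global existence}

We first record the local theory in the form that we need.

\begin{lemma}\label{lem.local}
For each integer $s\ge6$, there is an $\varepsilon_s>0$ so that, if $f,g\in\mathcal H$ are compatible and $\|f\|_{H^{2s}}+\|g\|_{H^{2s-1}}\le\varepsilon_s$, then \eqref{main.equation} has a unique solution $u\in\D_1$. Moreover,
$$\sup_{0\le t\le1}\|\la x\ra|u|_s\|_2\lesssim\|\la x\ra|u|_s(0,\cd)\|_2 .$$
\end{lemma}

\pf{Lemma \ref{lem.local}}
This is the usual iteration (cf.\ \cite[Section 9]{KSS1}), which we go through to confirm that compactness plays no role. Let $u_0=\sum_j\beta(L_jt)t^jf_j/j!$. Here $\beta\in C_c^\infty(\R)$ equals $1$ near $0$, $L_j=1$ for $j\le s$, and the other $L_j$ increase rapidly. Then $u_0\in\D_1$ and $\||u_0|_s\|_2\lesssim\varepsilon_s$. We define $u_{l+1}$ by
$$\Box_{\gamma(u_l,u_l')}u_{l+1}=G(u_l,u_l'),$$
with the initial and boundary conditions of \eqref{main.equation}.

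Suppose that $u_l\in\D_1$ is small and has the same Taylor series as $u_0$ at $t=0$. Then $\la x\ra(u_{l+1}-u_0)$ is to solve a linear Dirichlet problem with the same principal part and with zero data. Its coefficients are bounded with all derivatives, and its forcing term vanishes to infinite order at $t=0$. Galerkin's method, with the energy inequality applied to each time derivative, gives a solution in $C^\infty([0,1];H_0^1(\Omega))$ which also vanishes to infinite order at $t=0$. The local regularity estimates for the strongly elliptic spatial part of the operator are uniform by \eqref{uniform}, and they show that $u_{l+1}\in\D_1$.

Let $A_{l,i}=\sup_{t\le1}\|\la x\ra^i|u_l|_s\|_2$ for $i=0,1$. The energy inequality for $\la x\ra^i\partial_t^ju_{l+1}$, $j<s$, together with the elliptic estimates and Sobolev's lemma, gives
$$A_{l+1,i}\lesssim\|\la x\ra^i|u_0|_s(0,\cd)\|_2+A_{l,0}A_{l+1,i}+(A_{l,0}+A_{l+1,0})A_{l,i}.$$
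Thus $A_{l,0}\lesssim\varepsilon_s$ for all $l$, and $\limsup A_{l,1}\lesssim\|\la x\ra|u_0|_s(0,\cd)\|_2$. For $k>s$, the same estimates show that $y_l(t)=\|\la x\ra|u_l|_k\|_2$ satisfies $y_{l+1}(t)\le C+C\int_0^t(y_l+y_{l+1})$, where $C$ depends on the data and on the bounds of order $k-1$. By induction on $k$, the sequence is bounded in $\D_1$. The energy inequality for differences shows that it converges geometrically in the norm $\sup_t\||\cd|_1\|_2$, and it also gives uniqueness.\qed

\medskip
We turn to Theorem \ref{main.theorem}. By \eqref{data} and the equation, $\|\la x\ra|u|_{M+1}(0,\cd)\|_2\lesssim\varepsilon$. Let $\eta=A\varepsilon$, where $A\ge1$ is to be chosen. We assume that $T\ge1$ and that $u\in\D_T$ is a solution with
\begin{equation}\label{boot}
\|[u]_K(t,\cd)\|_2\le\eta,\qquad0\le t\le T .
\end{equation}
By Lemma \ref{lem.local} with $s=K+1$, this holds for $T=1$ if $A$ is large and $\varepsilon$ is small. For $\lambda=1,2,4,\dots$, we define regions away from the light cone by
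$$\Sigma_\lambda=\{(t,x)\in[0,T]\times\Omega\,:\,\lambda\le\tau_+<2\lambda,\ \tau_-\ge\tau_+^{1-12\delta}\}.$$
For $\eta$ sufficiently small, we shall prove in turn that, on $[0,T]$,
\begin{enumerate}
\item[{\em (i.)}] $\||u|_{M+1}\|_2\lesssim\eta(1+t)^{\delta/2}$,
\item[{\em (ii.)}] $\|\tau_+^{-\delta}[u]_{K+10}\|_2\lesssim\eta$,
\item[{\em (iii.)}] $\int_0^T\|\1_{\Sigma_\lambda}|u|_{K+2}\|_\infty\,dt\lesssim\eta\lambda^{29\delta-\frac1{144}}$,
\item[{\em (iv.)}] $\|[u]_K\|_2\le C_*(\varepsilon+\eta^2)$.
\end{enumerate}
The constants are independent of $A$, $\varepsilon$, and $T$.

If $A\ge4C_*$ and $\varepsilon$ is small, then {\em (iv.)} is \eqref{boot} with $\eta/2$ in place of $\eta$. By \eqref{bracket} and Lemma \ref{lem.local} with $s=6$, the solution extends to $[0,T+1]$. By continuity, it is then global and satisfies \eqref{boot} for all $t$.

\subsection{Preliminary results}
By \eqref{boot} and Lemma \ref{lem.sob} with $\kappa=0$, we have \eqref{decay} as well as
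\begin{equation}\label{prelim}
|\gd u|_{K-2}\lesssim\eta\tau_+^{-1},\qquad|u'|_{K-3}\lesssim\eta W,\qquad|u|_{K-2}\lesssim\eta\tau_+^{-1+\delta/2}.
\end{equation}
In particular, Lemma \ref{lem.null} applies. By \eqref{null3}, so does Lemma \ref{lem.energy}.

\subsection{Proof of {\em (i.)}}
Let
$$Y=\eta^2+\sum_{j\le M}E[\partial_t^ju],\qquad Z=\sum_{j\le M}\|W\gd\partial_t^ju\|_2 .$$
Since $\|u\|_2\le\eta$, it follows from \eqref{ell}, \eqref{null1}, and \eqref{prelim} that
$$\||u|_{M+1}\|_2\lesssim Y^{1/2}+\eta\||u|_{M+1}\|_2,$$
and the last term can be absorbed. Both $W\la r\ra^{-1}$ and $W|u|_{K-2}$ are $O(\tau_+^{-1})$. Thus, \eqref{ell.good} and \eqref{null1} give
$$\|W|\gd u|_M\|_2\lesssim Z+(1+t)^{-1}Y^{1/2}.$$
Using these two bounds, \eqref{null4}, and \eqref{prelim} in \eqref{energy}, we obtain
$$Y'+c\eta(1+t)Z^2\le C\eta(1+t)^{-1}Y+C\eta ZY^{1/2}.$$
Hence $Y'\le C\eta(1+t)^{-1}Y$. As $Y(0)\lesssim\eta^2$, we have $Y\lesssim\eta^2(1+t)^{C\eta}$, which proves {\em (i.)} once $C\eta\le\delta$.

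\subsection{Proof of {\em (ii.)}}
We interpolate in the time variable between \eqref{boot} and {\em (i.)}. Fix $t_0\in[0,T]$ and an interval $I\subset[0,T]$ of length one which contains $t_0$. Let $\tau_\pm^0=\la t_0\pm r\ra$. For dyadic $\lambda\ge1$, we view
$$h(t)=\bigl(\tau_+^0\gd\partial_t^Ku,\ \tau_-^0\partial_t^Ku',\ \tau_+^0\la r\ra^{-1}\partial_t^Ku\bigr)(t,\cd)$$
as an element of $L^2(\Omega\cap\{\lambda\le\tau_+^0<2\lambda\})$. This set is empty unless $t_0\le2\lambda$. On $I$, we therefore have $\|h\|\lesssim\eta$ by \eqref{boot} and $\|\partial_t^{M-K}h\|\lesssim\eta\lambda^2$ by {\em (i.)}. The Landau--Kolmogorov inequality on $I$ and \eqref{constants} give
$$\|\partial_t^jh(t_0)\|\lesssim\eta\lambda^{2j/(M-K)}\le\eta\lambda^{\delta/2},\qquad j\le10 .$$
Multiplying by $\lambda^{-\delta}$ and summing, we see that $\|\tau_+^{-\delta}[\partial_t^ju]_0\|_2\lesssim\eta$ for all $j\le K+10$. By \eqref{null1}, \eqref{prelim}, and {\em (i.)}, we also have
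$$\|\tau_+^{1-\delta}|F|_{K+9}\|_2\lesssim\eta(1+t)^{-\delta/2}\||u|_{M+1}\|_2\lesssim\eta^2 .$$
Now {\em (ii.)} follows from \eqref{ell.conf}.

We note what this gives for the nonlinearity. By {\em (ii.)} and \eqref{sob3}, $|u|_{K+8}\lesssim\eta\tau_+^{-1+2\delta}$. Using \eqref{bracket} and {\em (ii.)} again, it follows that
\begin{equation}\label{Pbound}
\bigl\|\tau_+^{1-3\delta}\bigl(|\gd u|_{K+7}+|u|_{K+8}^2\bigr)\bigr\|_2\lesssim\eta .
\end{equation}
By \eqref{null2}, we conclude that
\begin{equation}\label{Fbound}
\|\tau_+^{2-5\delta}|F|_{K+6}\|_2\lesssim\eta^2 .
\end{equation}

\subsection{Proof of {\em (iii.)}}
For $\lambda\le2$, the estimate follows from $|u|_{K+8}\lesssim\eta$. Otherwise, let $\ell=\lambda^{1-12\delta}\ge2$ and $T_\lambda=\min(T,2\lambda)$. Let $\chi$ be the convolution in $\R^{1+3}$ of the indicator function of $\{|t-r|\ge\ell/2\}$ with a standard mollifier of radius $\ell/10$. Then $\chi=1$ near $\Sigma_\lambda$ and $|\partial^a\chi|\lesssim\ell^{-|a|}$. On the part of its support where $0\le t\le T_\lambda$, we have $\ell\lesssim\tau_-\le\tau_+\lesssim\lambda+\tau_-$. For such $t$, \eqref{boot}, {\em (ii.)}, and \eqref{Fbound} give
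$$\|u\|_2\le\eta,\quad\||u'|_{K+10}\|_{L^2(\operatorname{supp}\chi)}\lesssim\eta\lambda^\delta\ell^{-1},\quad\||F|_{K+6}\|_{L^2(\operatorname{supp}\chi)}\lesssim\eta^2\lambda^{5\delta}\ell^{-2}.$$

Set $v=\chi u\in\D_T$. In the derivatives of $[\Box,\chi]u$, every term has at least one derivative on $\chi$, and it has at least two if $u$ is not differentiated. Therefore, for $t\le T_\lambda$,
$$\||v'|_{K+6}\|_2\lesssim\eta\lambda^{-1+13\delta},\qquad\||\Box v|_{K+5}\|_2\lesssim\eta\lambda^{-2+29\delta}.$$
We apply Theorem \ref{thm.avg} to $\partial_t^jv$, $j\le K+5$, on $[0,T_\lambda]$. Together with \eqref{ell.sup}, it yields
$$\int_0^{T_\lambda}\||v|_{K+2}\|_\infty\,dt\lesssim\int_0^{T_\lambda}\Bigl(\sum_{j\le K+5}\|\partial_t^jv\|_\infty+\||\Box v|_{K+3}\|_2\Bigr)dt\lesssim\eta\lambda^{29\delta-\frac1{144}} .$$
Since $t\le T_\lambda$ on $\Sigma_\lambda$, this proves {\em (iii.)}.

\subsection{Proof of {\em (iv.)}}
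Let $\Sigma=\bigcup_\lambda\Sigma_\lambda$ and $j\le K$. We apply Proposition \ref{prop.conf} to $\partial_t^ju$, with $F_1=\1_\Sigma\,\partial_t^jF$ and $F_2=\partial_t^jF-F_1$.

By \eqref{null2}, \eqref{Pbound}, and {\em (iii.)},
$$\int_0^T\|\tau_+F_1\|_2\,dt\lesssim\sum_\lambda\eta\lambda^{3\delta}\int_0^T\|\1_{\Sigma_\lambda}|u|_{K+2}\|_\infty\,dt\lesssim\eta^2\sum_\lambda\lambda^{32\delta-\frac1{144}}\lesssim\eta^2,$$
because $32\delta<1/144$. Where $F_2\neq0$, we have $\tau_-\le\tau_+^{1-12\delta}$, and hence $\tau_+\tau_-^{(1+\delta)/2}\le\tau_+^{(3-11\delta)/2}$. By \eqref{Fbound},
$$\|\tau_-F_2\|_2\lesssim\eta^2(1+t)^{-1-7\delta},\qquad\|\tau_+\tau_-^{(1+\delta)/2}F_2\|_2\lesssim\eta^2(1+t)^{-(1+\delta)/2}.$$
The first of these is integrable in $t$, and the second is square integrable. Thus \eqref{conf} gives $\|[\partial_t^ju]_0\|_2\lesssim\varepsilon+\eta^2$ for $j\le K$. By \eqref{Fbound}, we also have $\|\tau_+|F|_{K-1}\|_2\lesssim\eta^2$, and so \eqref{ell.conf} with $\kappa=0$ proves {\em (iv.)}.

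This closes the continuity argument, so the solution is global and satisfies \eqref{decay}. Finally, \eqref{Fbound} shows that $F\in L^1([0,\infty);L^2(\Omega))$. As the linear Dirichlet evolution is unitary on the energy space, Duhamel's formula produces $u_+$. The proof of Theorem \ref{main.theorem} is complete.\qed

\end{document}
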